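\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PVI}{${\rm P}_{\rm VI}$}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\vin}{\varphi_{\rm in}}
\newcommand{\vout}{\varphi_{\rm out}}

\begin{document}

\title[The Fisher--Hartwig Constant for Matrix Symbols]
{The Fisher--Hartwig Constant for Matrix Symbols and the Sixth Painlev\'e Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generating function for the numbers of eigenvalues of a random unitary matrix in given arcs is a Toeplitz determinant whose symbol is a step function, and its large $N$ form is given by the Fisher--Hartwig formula. For a matrix valued step function the power of $N$ is known, but the constant has been available only as an operator determinant. We evaluate this constant. For any matrix size and any number of jumps it is proportional to the product of two $\tau$-functions of the Schlesinger system. It factorises when jumps coalesce, which reduces its normalisation to the case of three jumps. That case is solved in terms of the Barnes $G$-function whenever one jump is a scalar plus a matrix of rank one, and so for all $2\times2$ symbols. With four jumps the answer is a product of two general $\tau$-functions of \PVI, normalised by Jimbo's boundary condition.
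\end{abstract}

\maketitle

\section{Introduction}

\subsection{Step symbols and $\tau$-functions}
Divide the unit circle $\TT$ into arcs, and ask how the eigenvalues of a Haar distributed $N\times N$ unitary matrix are shared among them. The generating function for these probabilities is a Toeplitz determinant
\begin{equation}
 D_N(\vp)=\det[\vp_{j-k}]_{j,k=0}^{N-1},\qquad
 \vp_k=\frac1{2\pi}\int_0^{2\pi}\vp(e^{i\theta})e^{-ik\theta}\,d\theta ,
\end{equation}
whose symbol $\vp$ is constant on each arc. Its behaviour for large $N$ is given by the Fisher--Hartwig formula. Let $G$ be the Barnes function, and put
\[
 g(w)=G(1+w)G(1-w),\qquad u_\beta(e^{i\theta})=e^{i\beta(\theta-\pi)}\quad(0<\theta<2\pi).
\]
Let $V$ be smooth, let $V_+$ and $V_-$ be the parts of its Fourier series with positive and negative index, and let $|\Re\beta_j|<\frac12$. For $f=e^V\prod_ju_{\beta_j}(z/z_j)$ the formula reads
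\begin{multline}\label{FH}
 D_N(f)\sim e^{NV_0}\exp\Big(\sum_{k\ge1}kV_kV_{-k}\Big)
 \prod_jN^{-\beta_j^2}g(\beta_j)\,e^{\beta_j(V_+(z_j)-V_-(z_j))}\\
 \times\prod_{j<k}|z_j-z_k|^{2\beta_j\beta_k}.
\end{multline}
A step function has $V$ constant and $\sum\beta_j=0$.

This paper concerns the same problem when $\vp$ takes values in $GL_r(\CC)$. The determinant, now of size $rN$, is the expectation of the local rotation $\vp$ in the ground state of $r$ species of free fermions on a ring. For diagonal $\vp$ it is a product of $r$ unitary averages. No such reduction is available when the values of $\vp$ cannot be made simultaneously triangular.

Let the jumps be at $z_1,\dots,z_m$, in anticlockwise order, and write $\vp(z_j-)$ and $\vp(z_j+)$ for the values just before and just after $z_j$. Define the exponents $B_j$ by
\begin{equation}
 M_j:=\vp(z_j+)^{-1}\vp(z_j-)=e^{2\pi iB_j},\qquad b_j:=\tr B_j^2 ,
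\end{equation}
and let $\beta_{j,a}$ be the eigenvalues of $B_j$. By a \emph{step symbol} we shall always mean a piecewise constant $\vp$ such that
\begin{equation}\label{strip}
 |\Re\beta_{j,a}|<\tfrac12\quad\text{for all }j,a,\qquad \sum_j\tr B_j=0 .
\end{equation}
For values in $SL_2(\CC)$ this says only that no $M_j$ has a negative eigenvalue. The $B_j$ need not be diagonalisable. Let $\log\mu(\vp)$ be the mean of $\log\det\vp$, taken on a branch which drops by $2\pi i\tr B_j$ at $z_j$. It is known \cite{BEV} that
\begin{equation}\label{Edef}
 D_N(\vp)=\mu(\vp)^N\prod_j\Big(N^{-b_j}\prod_ag(\beta_{j,a})\Big)\big(E(\vp)+o(1)\big).
\end{equation}
Our problem is to evaluate $E(\vp)$.

Since $M_m\cdots M_1=I$, the jumps are the monodromy data of a linear differential equation. Identify $\TT$ with $\RR\cup\{\infty\}$ by $z=(x-i)/(x+i)$, and place the jumps at $x_1<\dots<x_{m-1}$ and $x_m=\infty$. The Riemann--Hilbert problem $\Psi_+=\Psi_-\vp$ on $\RR$, with exponents $B_j$, leads to a Fuchsian system and to its $\tau$-function \cite{JMU},
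\begin{equation}\label{tau}
 \frac{d\Psi}{dx}=\sum_{j<m}\frac{A_j}{x-x_j}\Psi,\qquad
 \frac{\partial\log\tau}{\partial x_j}=H_j:=\sum_{k<m,\;k\ne j}\frac{\tr A_jA_k}{x_j-x_k}.
\end{equation}
As the $x_j$ move, the $A_j$ obey the Schlesinger equations, up to a simultaneous conjugation. For $r=2$ and $m=4$ these are equivalent to \PVI. The same objects for the symbol $\vp^{-1}$ will be written $\Psi^\vee$, $H_j^\vee$, $\tau^\vee$.

\subsection{Historical Overview}
Formula (\ref{FH}) is part of a conjecture of Fisher and Hartwig \cite{FH}. In the range stated it is due to Basor \cite{Ba78,Ba79} and B\"ottcher \cite{Bo82}, and the scalar theory was completed by Ehrhardt \cite{Eh} and by Deift, Its and Krasovsky \cite{DIK}. For finite $N$, Forrester and Witte \cite{FW04} showed that a scalar determinant with two singularities is a $\tau$-function of \PVI. In \cite{FW06} they found its boundary conditions and compared them with the expansions of Jimbo \cite{Ji}. The monodromy data which emerge from that comparison are reducible, or contain a scalar matrix, so that only classical solutions of \PVI\ occur.

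For smooth matrix symbols Widom \cite{Wi74,Wi76} proved (\ref{Edef}) with
\begin{equation}\label{SW}
 E(\vp)=\det T(\vp)T(\vp^{-1}),
\end{equation}
where $T(\vp)$ is the Toeplitz operator, and he gave a formula for the variation of this constant. For matrix symbols with jumps, the power of $N$ was conjectured in work on entanglement entropy by Ares, Esteve, Falceto and de Queiroz \cite{AEFQ}. Basor, Ehrhardt and Virtanen \cite{BEV} proved (\ref{Edef}) for a wide class of piecewise continuous symbols, with the constant expressed as an operator determinant. We know of no evaluation of it for non-commuting jumps.

Operator determinants are linked to isomonodromy by work of Palmer \cite{Pa}, of Gavrylenko and Lisovyy \cite{GL}, and of Cafasso, Gavrylenko and Lisovyy \cite{CGL}. The last paper is the closest to our Section \ref{Siso}. It obtains $\tau$-functions as constants (\ref{SW}) for auxiliary smooth symbols, on contours which separate the singular points. These symbols are built from solutions of simpler monodromy problems. In our setting the symbol is given, the singular points lie on the contour, and the determinant has a definite normalisation which must be found. A related normalisation problem, the ratio of the constants in Jimbo's expansions at two fixed singularities, was solved for \PVI\ by Its, Lisovyy and Prokhorov \cite{ILP}.

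The simplest case of our results is the following. Let $\vp$ take three values in $SL_2(\CC)$, and let $B_j$ have eigenvalues $\pm\theta_j/2$. Then
\begin{equation}\label{three}
 \lim_{N\to\infty}N^{(\theta_1^2+\theta_2^2+\theta_3^2)/2}D_N(\vp)
 =C(\theta_1,\theta_2,\theta_3)\prod_jg(\theta_j/2)^2
 \prod_{j<k}|z_j-z_k|^{(\theta_l^2-\theta_j^2-\theta_k^2)/2},
\end{equation}
where $\{j,k,l\}=\{1,2,3\}$ and
\begin{equation}\label{C2}
 C(\theta_1,\theta_2,\theta_3)=
 \frac{\prod_{\pm,\pm,\pm}G\big(1+\frac12(\pm\theta_1\pm\theta_2\pm\theta_3)\big)}
      {\prod_{j=1}^3G(1+\theta_j)G(1-\theta_j)} .
\end{equation}
The factor $C$ equals $1$ for commuting jumps, and it is the correction which non-commutativity makes to (\ref{FH}). Products of this form, and of the more general form found in Theorem \ref{Tthree}, are familiar as three-point constants in conformal field theory \cite{FL}. They also occur in the series expansions of $\tau$-functions \cite{GIL12,GIL18}.

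In Section \ref{Sloc} we revise the localisation method which gives (\ref{Edef}), in the form that we need. In Section \ref{Siso} we prove, for all $r$ and $m$, that $E(\vp)$ is a constant multiple of $\tau\tau^\vee$, up to an elementary factor (Theorem \ref{Ttau}). The multiple is fixed by a boundary condition, derived in Section \ref{Sbc}, which says that $E(\vp)$ factorises when jumps coalesce (Theorem \ref{Tfact}). The three-jump constants which result are computed in Section \ref{Sthree} (Theorem \ref{Tthree}). These results are put together in Section \ref{SPVI}. They give the constant for generic $SL_2$ symbols with any number of jumps, and for a corresponding class of symbols in every rank (Theorems \ref{Tgen} and \ref{TPVI}).

\section{Localisation of the Determinant}\label{Sloc}

Let $P$ be the orthogonal projection of $L^2(\TT,\CC^r)$ onto the Hardy space $H^2$. Put $Q=I-P$, $T(f)=PfP$ and $\tilde f(z)=f(1/z)$. We call $f$ \emph{regular} if $T(f)$ and $T(\tilde f)$ are invertible on $H^2$. A family is \emph{uniformly regular} if the symbols and these inverses are uniformly bounded. As $QfQ$ is unitarily equivalent to $T(\tilde f)$, the identity
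\[
 T(f^{-1})^{-1}=PfP-PfQ(QfQ)^{-1}QfP
\]
shows that the operators $T(f^{-1})$ then have uniformly bounded inverses too.

Two kinds of symbol will be called \emph{elementary}:
\begin{itemize}
\item[(a)] a smooth $f$ with $\|f-I\|_\infty<\frac12$;
\item[(b)] $f=\exp(2\pi iB\chi)$, where $B$ is a constant matrix whose eigenvalues satisfy $|\Re\beta|<\frac12$, and $\chi:\TT\to[0,1]$ is smooth except at one point at most, near which it is $0$ on one side and $1$ on the other.
\end{itemize}
In case (b) we may take $B$ triangular. The diagonal entries $e^{2\pi i\beta\chi}$ then take values in a compact subset of an open half plane whose boundary passes through $0$. Hence $T(f)$, $T(\tilde f)$ and their finite sections have inverses bounded independently of $N$ and $\chi$. The same is clear in case (a). The asymptotic form (\ref{Edef}) holds in case (a) by Widom's theorem. In case (b) it holds by (\ref{FH}), which gives
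\begin{equation}\label{q}
 E(e^{2\pi iB\chi})=\exp\big(q(\chi)\tr B^2\big).
\end{equation}
Here $q(\chi)=q(1-\chi)$ is a real number independent of $B$. In both cases $E(f)\ne0$.

A symbol is \emph{admissible} if it is a finite product of elementary symbols, no two of which jump at the same point. In such a product the exponents are conjugate to those of the factors, and $\mu$ is multiplicative.

\begin{lemma}\label{Ldec}
Let $\vp$ be smooth apart from finitely many jumps, and locally constant on each side of each jump. Suppose that $|\Re\beta_{j,a}|<\frac12$, and that the increments of $\log\det\vp$ along the arcs add up to $2\pi i\sum_j\tr B_j$. Then $\vp$ is admissible. In particular every step symbol is admissible.
\end{lemma}
\begin{proof}
Let $v_j=\exp(2\pi iB_j\chi_j)$ be of type (b), with $\chi_j$ supported in a short arc ending at $z_j$ and equal to $1$ just before $z_j$. Write
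\begin{equation}\label{dec}
 \vp=a\,v_1\cdots v_m .
\end{equation}
Then $a$ equals $\vp(z_j+)$ near $z_j$, so it is smooth, and $\det a$ has winding number zero. Thus $a$ lies in the identity component of the group of smooth loops in $GL_r(\CC)$. It is therefore a product of symbols of type (a).
\end{proof}

\begin{lemma}\label{Ltrace}
Let $f^\ep$ and $h^\ep$ be uniformly bounded and converge almost everywhere as $\ep\to0$. Suppose that they are smooth and independent of $\ep$ outside the disjoint closed sets $Z$ and $Z'$ respectively. Then
\[
 T(f^\ep h^\ep)-T(f^\ep)T(h^\ep)=Pf^\ep Qh^\ep P
\]
is of trace class, and converges in trace norm to its value at the limit symbols.
\end{lemma}
\begin{proof}
Take smooth scalar functions $\rho,\rho'$ with disjoint supports, equal to $1$ near $Z,Z'$ respectively. Split $f^\ep=f^\ep\rho+f^\ep(1-\rho)$, and split $h^\ep$ in the same way using $\rho'$. Each of the four resulting terms contains one of the operators $Pf^\ep(1-\rho)Q$, $Qh^\ep(1-\rho')P$, $\rho Q\rho'$. These have smooth kernels and do not depend on $\ep$. The remaining factors converge strongly, together with their adjoints.
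\end{proof}

For regular admissible $f_1,\dots,f_k$ with disjoint sets of jumps we can therefore define
\[
 \delta(f_1,\dots,f_k)=\det\big(T(f_1\cdots f_k)\,T(f_k)^{-1}\cdots T(f_1)^{-1}\big).
\]
The next result is in essence contained in \cite{BEV}, and its proof follows the method of \cite{Ba79}.

\begin{proposition}\label{Ploc}
The asymptotic form (\ref{Edef}) holds for every admissible $\vp$, and $E(\vp)\ne0$ if and only if $\vp$ is regular. For $f_1,\dots,f_k$ as above,
\begin{equation}\label{prod}
 E(f_1\cdots f_k)=\delta(f_1,\dots,f_k)\,\delta(\tilde f_1,\dots,\tilde f_k)\prod_iE(f_i).
\end{equation}
For step symbols with jumps at fixed points, $E(\vp)$ is holomorphic in the values of $\vp$.
\end{proposition}
\begin{proof}
Suppose first that the $f_i$ are elementary, and let $\vp$ be their product. Let $P_N$ project onto the first $N$ Fourier modes, let $W_N$ reverse their order, and put $T_N(f)=P_NT(f)P_N$. Consider bounded sequences $X_N=P_NX_NP_N$ such that $X_N$, $W_NX_NW_N$ and their adjoints converge strongly. They form an algebra, which contains $T_N(f_i)^{\pm1}$. The sequences
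\begin{equation}\label{ideal}
 P_NKP_N+W_NLW_N+Y_N,\qquad K,L\text{ of trace class},\quad\|Y_N\|_1\to0,
\end{equation}
form an ideal in this algebra. By Widom's identity \cite{Wi76},
\[
 T_N(fh)-T_N(f)T_N(h)=P_NfQhP_N+W_N\tilde fQ\tilde hW_N .
\]
Together with Lemma \ref{Ltrace}, this shows that $T_N(\vp)T_N(f_k)^{-1}\cdots T_N(f_1)^{-1}-P_N$ has the form (\ref{ideal}). Taking strong limits identifies $I+K$ and $I+L$ with the operators in the two determinants in (\ref{prod}).

Since $W_N\to0$ weakly, the product of the first two terms of (\ref{ideal}) tends to $0$ in trace norm. Hence $D_N(\vp)/\prod_iD_N(f_i)\to\det(I+K)\det(I+L)$. This proves (\ref{Edef}) and (\ref{prod}) for elementary factors. The limit is non-zero exactly when $T(\vp)$ and $T(\tilde\vp)$ are invertible.

For general $f_i$, decompose each into elementary factors. Then $T(f_i)$ is the product of their Toeplitz operators, multiplied by an operator $I+K_i$ with $K_i$ of trace class. So (\ref{prod}) follows, because the determinant is multiplicative and is invariant under conjugation.

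Finally, let the values of a step symbol vary near given values, for which $a=a_0$ in (\ref{dec}). Then $aa_0^{-1}$ and the $v_j$ are elementary and vary holomorphically. So do the trace class operators in Lemma \ref{Ltrace}, and hence so does the right hand side of (\ref{prod}).
\end{proof}

\begin{lemma}\label{Lcont}
Let $f_1^\ep,\dots,f_k^\ep$ $(\ep\ge0)$ be admissible and uniformly regular, with product $\vp^\ep$. Suppose that $f_i^\ep\to f_i^0$ almost everywhere, and that $f_i^\ep$ is smooth and independent of $\ep$ outside $Z_i$, where the $Z_i$ are disjoint closed sets. Then
\[
 \frac{E(\vp^\ep)}{\prod_iE(f_i^\ep)}\longrightarrow\frac{E(\vp^0)}{\prod_iE(f_i^0)} .
\]
If $\vp^0$ is regular, then $\vp^\ep$ is uniformly regular for small $\ep$.
\end{lemma}
\begin{proof}
The operators $T(f_i^\ep)^{\pm1}$ and their adjoints converge strongly. By Lemma \ref{Ltrace}, $T(\vp^\ep)=(I+K^\ep)\prod_iT(f_i^\ep)$ with $K^\ep\to K^0$ in trace norm. The same holds for the reflected symbols. Both assertions follow, the first by (\ref{prod}).
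\end{proof}

\begin{proposition}\label{Pmob}
Let $\vp$ be admissible, and let $\gamma$ be a M\"obius transformation of the unit disc. Then $E(\tilde\vp)=E(\vp)$ and
\[
 E(\vp\circ\gamma)=E(\vp)\prod_j|\gamma'(\gamma^{-1}z_j)|^{b_j}.
\]
\end{proposition}
\begin{proof}
The first formula holds because $D_N(\tilde\vp)=D_N(\vp)$. The unitary map $h\mapsto\sqrt{\gamma'}\,h\circ\gamma$ commutes with $P$. Hence the determinants $\delta$, and the constant (\ref{SW}) of a smooth symbol, are M\"obius invariant. By (\ref{prod}) it remains to treat a symbol of type (b) with a jump at some point $\zeta$.

For such a symbol, (\ref{q}) shows that the ratio of the two sides is $\exp(d\tr B^2)$ with $d$ real. Two choices of $\chi$ differ by a smooth function, possibly after one of them is replaced by $1-\chi$. So $d=d(\zeta)$ depends only on $\zeta$ and $\gamma$. A scalar step symbol with two jumps has $E=|\zeta_1-\zeta_2|^{-2\beta^2}$, which satisfies the stated formula. Therefore $d(\zeta_1)+d(\zeta_2)=0$ whenever $\zeta_1\ne\zeta_2$, and this forces $d=0$.
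\end{proof}

From now on we work mainly on the line. The appropriate normalisation there is
\begin{equation}\label{F}
 F(\vp)=E(\vp)\prod_jn(x_j)^{b_j},\qquad n(x)=\frac2{1+x^2}\quad(x\in\RR),\qquad n(\infty)=2 .
\end{equation}
Formulas (\ref{q}) and (\ref{prod}) and Lemma \ref{Lcont} hold equally for $F$, with a different real $q(\chi)$. A scalar step symbol has $F=\prod|x_j-x_k|^{2\beta_j\beta_k}$, the product being over pairs of finite jumps. By Proposition \ref{Pmob}, $F$ is translation invariant, and
\begin{equation}\label{dil}
 F(\vp(\cdot/\ep))=\ep^{\,b_\infty-\sum_{x_j\ne\infty}b_j}F(\vp).
\end{equation}
Multiplying $\vp$ on either side by a constant invertible matrix does not change $F$.

\section{Isomonodromy Formulation of the Constant}\label{Siso}

We first recall the classical construction of the system (\ref{tau}). A subscript $+$ refers to the upper half plane, that is to the inside of $\TT$, and a subscript $-$ to the lower half plane.

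\begin{lemma}\label{LRH}
Let $\vp$ be a step symbol with $T(\vp)$ invertible. There is a unique function $\Psi$, holomorphic and invertible off $\RR$, such that $\Psi(-i)=I$, $\Psi_+=\Psi_-\vp$, and
\[
 \Psi_+(x)=\hat\Psi_j(x)(x-x_j)^{B_j}\quad\text{near }x_j .
\]
Here $\hat\Psi_j$ is holomorphic and invertible at $x_j$, and the local coordinate at $\infty$ is $-1/x$. On the circle, $\Psi_+^{-1}=T(\vp)^{-1}I$.
\end{lemma}
\begin{proof}
Work on the circle. Put $Y_+=T(\vp)^{-1}I$ and $Y_-=\vp Y_+$. Since $PY_-=I$, the function $Y_-$ extends outside $\TT$, with the value $I$ at $z=\infty$. Thus $Y_+$ continues analytically across each arc, as a constant matrix times $Y_-$. By the definition of $B_j$, the continuation of $(z-z_j)^{B_j}Y_+$ is single valued in a punctured neighbourhood of $z_j$.

Hardy class functions are $O(\big||z|-1\big|^{-1/2})$. By (\ref{strip}) and the mean value property on discs, this single valued function is $O(|z-z_j|^{c-1})$ for some $c>0$. So it is holomorphic at $z_j$.

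The scalar problem for $\det\vp$ is solved by constant multiples of $\prod_j(z-z_j)^{-\tr B_j}$ on the two sides of $\TT$. The ratio of $\det Y$ to this solution is holomorphic on the sphere and is non-zero at $z=\infty$, so it is a non-zero constant. Hence $\Psi=Y^{-1}$ has the stated properties. It is unique because the ratio of two solutions is holomorphic on the sphere.
\end{proof}

It follows that $\Psi'\Psi^{-1}$ has the form in (\ref{tau}), with $A_j$ conjugate to $B_j$. The function
\[
 \Theta=\tfrac12\tr(\Psi^{-1}\Psi')^2
\]
is then rational, with residue $H_j$ at $x_j$. For a smooth regular symbol the formula $\Psi_+^{-1}=T(\vp)^{-1}I$ gives the Wiener--Hopf factorisation $\vp=\Psi_-^{-1}\Psi_+$, with smooth factors. We define $\Theta$ in the same way in that case. The next result is Widom's variational formula.

\begin{lemma}[Widom \cite{Wi74}]\label{LW}
Let $\vp_s$ be a smooth family of smooth regular admissible symbols, and put $\alpha=(\partial_s\vp_s)\vp_s^{-1}$. Then
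\begin{equation}\label{var}
 \partial_s\log E(\vp_s)=\frac1{2\pi i}\int\tr\Big[\alpha\Big(\Psi_-^{-1}\Psi_-'-(\Psi_+^\vee)^{-1}(\Psi_+^\vee)'\Big)\Big]dx .
\end{equation}
\end{lemma}
\begin{proof}
The integral does not depend on the coordinate, so we may work on the circle. It suffices to take $s=0$. Apply (\ref{prod}) to $\vp_s=(\vp_s\vp^{-1})\vp$, where $\vp=\vp_0$. As $E(\vp_s\vp^{-1})=1+O(s^2)$, the derivative equals
\begin{equation}\label{traces}
 \tr\big(P\alpha Q\vp\,T(\vp)^{-1}\big)+\tr\big(P\tilde\alpha Q\tilde\vp\,T(\tilde\vp)^{-1}\big).
\end{equation}
The operator $R=\vp T(\vp)^{-1}P=\Psi_-^{-1}P\Psi_-$ satisfies $PR=P$ and $RP=R$. So the first trace is $\tr\alpha(R-P)$. The kernel of $R-P$ is
\[
 \frac{\Psi_-(z)^{-1}\Psi_-(w)-I}{2\pi i(w-z)},
\]
which is smooth and equals $\Psi_-^{-1}\Psi_-'/2\pi i$ on the diagonal. This gives the first term in (\ref{var}). The second follows by reflection, using $\vp=(\Psi_+^\vee)^{-1}\Psi_-^\vee$.
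\end{proof}

To apply this to a step symbol we smooth the jumps. Fix a smooth $\rho:[-1,0]\to[0,1]$ which equals $1$ near $-1$ and $0$ near $0$. Let $\vp^\eta$ be equal to
\[
 \vp(x_j+)\exp\big(2\pi iB_j\,\rho((x-x_j)/\eta)\big)\quad\text{on }J_j=[x_j-\eta,x_j],
\]
and to $\vp$ elsewhere. At $\infty$ we use the coordinate $-1/x$. In the decomposition (\ref{dec}) this changes only the factors $v_j$, and they remain of type (b). Lemma \ref{Lcont} and (\ref{q}) give
\begin{equation}\label{smooth}
 F(\vp)=\lim_{\eta\to0}E(\vp^\eta)\exp\Big(-\sum_jb_jq_j(\eta)\Big).
\end{equation}
The real numbers $q_j(\eta)$ do not depend on the values of $\vp$. By translation invariance of $F$, they can also be kept fixed under small displacements of the finite jumps.

\begin{theorem}\label{Ttau}
Fix the values of a step symbol $\vp$, and suppose that $\vp$ is regular for some position of the jumps. Then there is a constant $c\ne0$ such that
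\begin{equation}\label{main}
 F(\vp)=c\,\tau(x_1,\dots,x_{m-1})\,\tau^\vee(x_1,\dots,x_{m-1})
\end{equation}
for all $x_1<\dots<x_{m-1}$.
\end{theorem}
\begin{proof}
We start near a regular position, and move one finite jump $x_j$. By Lemma \ref{Lcont}, $\vp^\eta$ is uniformly regular for small $\eta$ and small displacements. To see this, keep $a$ fixed in (\ref{dec}) and let $Z_j$ be a short interval within which $x_j$ moves.

Apply Lemma \ref{LW} to $\vp^\eta$. With $K=(\vp^\eta)'(\vp^\eta)^{-1}$, we have $\alpha=-K$ on $J_j$ and $\alpha=0$ elsewhere. Differentiating $\Psi_+=\Psi_-\vp^\eta$ and $\Psi_-^\vee=\Psi_+^\vee\vp^\eta$ gives
\begin{align*}
 \Theta_+-\Theta_-&=\tr\big(K\Psi_-^{-1}\Psi_-'\big)+\tfrac12\tr K^2,\\
 \Theta_-^\vee-\Theta_+^\vee&=\tr\big(K(\Psi_+^\vee)^{-1}(\Psi_+^\vee)'\big)+\tfrac12\tr K^2 .
\end{align*}
So $\Theta$ and $\Theta^\vee$ are holomorphic across $\RR$ away from the intervals $J_k$. The terms $\tr K^2$ cancel in (\ref{var}), and we obtain
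\[
 \frac{\partial}{\partial x_j}\log E(\vp^\eta)=\frac1{2\pi i}\oint(\Theta+\Theta^\vee)\,dx .
\]
The contour is a small fixed circle about $x_j$.

By uniform regularity, $T(\vp^\eta)^{-1}I\to T(\vp)^{-1}I$ in $H^2$. The boundary values of $\Psi^{-1}$ on both sides therefore converge in $L^2$. By Cauchy's formula, $\Theta$ converges uniformly on the contour to the function associated with $\vp$, and the same is true of $\Theta^\vee$. The argument applies along any convergent sequence of displacements, so the convergence is locally uniform in $x_j$. Integrating in $x_j$ and using (\ref{smooth}) gives
\[
 \frac{\partial}{\partial x_j}\log F(\vp)=H_j+H_j^\vee .
\]
Thus (\ref{main}) holds locally on the set where $F\ne0$.

It remains to show that $c$ does not change across zeros of $F$. We claim that $F$ is a smooth function of the positions. Move the jumps by a smooth family of diffeomorphisms of $\TT$ which act as translations of the line on the supports of the $\chi_j$, and transport all the elementary factors of $\vp$. Conjugation by the corresponding unitary operators on half-densities restores the original symbols. It replaces $P$ by a projection $P_s$, where $P_s-P$ has a kernel which is smooth in all variables including $s$ (see \cite[\S6.8]{PS}). Each operator $P_sfP_s+I-P_s$ thus differs from $PfP+Q$ by a term which is smooth in trace norm. So the determinants $\delta$ and the constants (\ref{SW}) are smooth in $s$, while the $F(v_j)$ are constant. This proves the claim.

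By the theorem of Miwa \cite{Mi} and Malgrange \cite{Ma}, the isomonodromic families continue meromorphically, and $\tau,\tau^\vee$ continue holomorphically, to all positions. Wherever $\vp$ is regular the continued families agree with those of Lemma \ref{LRH}, by uniqueness. Now follow a segment starting from a regular position, and suppose that (\ref{main}) holds up to some point of it. The Taylor series of $F$ and $c\tau\tau^\vee$ at that point agree, and they are not zero. So $F\neq0$ just beyond the point, and there $F=c'\tau\tau^\vee$. Comparing Taylor series gives $c'=c$. Hence (\ref{main}) holds on the whole segment.
\end{proof}

\begin{remark}
If $\vp$ is unitary, then $\Psi^\vee(x)$ is $(\Psi(\bar x)^*)^{-1}$ up to a constant left factor. In this case (\ref{main}) reads $F=c|\tau|^2$.
\end{remark}

\section{Boundary Conditions}\label{Sbc}

The differential equations (\ref{tau}) define $\tau$ only up to a factor, so the constant $c$ has to come from a boundary condition. This is supplied by letting a group of jumps coalesce.

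Let $\vout$ be a step symbol with a jump of exponent $B$ at $0$. Let $\vin$ be a step symbol with $\vin(\pm\infty)=\vout(0\pm)$, so that its exponent at $\infty$ is $-B$. For small $\ep>0$ define a step symbol by
\[
 \vp^\ep(x)=\begin{cases}\vin(x/\ep),&|x|<\sqrt\ep,\\ \vout(x),&|x|\ge\sqrt\ep .\end{cases}
\]
Put $b=\tr B^2$, and let $b_{\rm in}$ be the sum of the $b_j$ over the finite jumps of $\vin$.

\begin{theorem}\label{Tfact}
If $\vin$ is regular, then
\begin{equation}\label{fact}
 \lim_{\ep\to0}\ep^{\,b_{\rm in}-b}F(\vp^\ep)=F(\vin)F(\vout).
\end{equation}
\end{theorem}
\begin{proof}
After multiplication by a constant matrix we may assume that $\vout(0+)=I$ and $\vout(0-)=e^{2\pi iB}$. Choose $d>0$ so that $0$ is the only jump of $\vout$ in $[-3d,3d]$. Choose $R$ so that the finite jumps of $\vin$ lie in $(-R,R)$.

Let $\chi$ equal $1$ on $(-d,0)$ and $0$ outside $(-2d,0)$, and be smooth except at $0$. Let $\chi_1$ be smooth on $\RR$, equal to $1$ for $x\le-2R$ and to $0$ for $x\ge-R$. Both functions take values in $[0,1]$. The symbols
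\[
 v=e^{2\pi iB\chi(x)},\qquad u=e^{2\pi iB\chi_1(x)},\qquad u^\ep=e^{2\pi iB\chi_1(x)\chi(\ep x)}
\]
are of type (b). The first jumps at $0$, the second jumps at $\infty$, and the third is smooth. Let $\psi^\ep$ equal $\vin(x/\ep)$ for $|x|<\sqrt\ep$ and $v$ elsewhere. For small $\ep$,
\[
 \psi^\ep(\ep x)=(\vin u^{-1})(x)\,u^\ep(x),\qquad \vp^\ep=(\vout v^{-1})\,\psi^\ep .
\]
The symbols in brackets are admissible by Lemma \ref{Ldec}. The first equals $I$ near $\infty$, and the second equals $I$ near $0$.

Apply Lemma \ref{Lcont} to the first product, decomposing the bracket into elementary factors. Here $u^\ep\to u$, and the change is confined to a neighbourhood of $\infty$. With (\ref{dil}) we obtain
\[
 \frac{\ep^{\,b_{\rm in}}F(\psi^\ep)}{F(u^\ep)}\longrightarrow\frac{F(\vin)}{F(u)} .
\]
The lemma also shows that $\psi^\ep(\ep\,\cdot)$ is uniformly regular. Dilations act by unitary operators which commute with $P$, so $\psi^\ep$ is uniformly regular as well.

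We may therefore apply Lemma \ref{Lcont} to the second product, in which $\psi^\ep\to v$. This gives $F(\vp^\ep)/F(\psi^\ep)\to F(\vout)/F(v)$. By (\ref{q}), $F(u^\ep)/(F(u)F(v))=e^{bq_\ep}$, where $q_\ep$ is real and independent of $B$. Combining the two limits,
\[
 \ep^{\,b_{\rm in}}e^{-bq_\ep}F(\vp^\ep)\longrightarrow F(\vin)F(\vout).
\]

To find $q_\ep$, take $\vin=\vout$ to be the scalar symbol equal to $e^{2\pi i\beta}$ for $x<0$ and to $1$ for $x>0$, with $\beta\ne0$ real. Then $\vp^\ep=\vout$ and all three values of $F$ are $1$. Hence $q_\ep-\log\ep\to0$, and (\ref{fact}) follows.
\end{proof}

\section{Symbols with Three Jumps}\label{Sthree}

Any three points of $\TT$ can be moved to any other three in the same cyclic order by a M\"obius transformation. By Proposition \ref{Pmob}, a step symbol with three jumps therefore has
\begin{equation}\label{Cdef}
 E(\vp)=C(\vp)\prod_{j<k}|z_j-z_k|^{b_l-b_j-b_k},\qquad\{j,k,l\}=\{1,2,3\}.
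\end{equation}
The constant $C(\vp)$ depends only on the three values of $\vp$, and it is symmetric in them. It equals $F(\vp)$ when the jumps are at $0,1,\infty$, and it equals $1$ for diagonal symbols.

\begin{theorem}\label{Tthree}
Let $r\ge2$, and let $\vp$ be a step symbol with three jumps such that $B_2-\lambda I$ has rank at most one. Denote the eigenvalues of $B_2$ by $\lambda,\dots,\lambda,\lambda+\kappa$, and those of $B_1$ and $B_3$ by $\beta_a$ and $\gamma_a$. Then
\begin{equation}\label{Cr}
 C(\vp)=\frac{\prod_{a,a'=1}^rg(\beta_a+\gamma_{a'}+\lambda)}
 {g(\kappa)\prod_{a<a'}g(\beta_a-\beta_{a'})\,g(\gamma_a-\gamma_{a'})} .
\end{equation}
\end{theorem}

For $r=2$ the hypothesis always holds, and (\ref{Cr}) gives (\ref{three}) and (\ref{C2}). The proof uses two lemmas. The first allows us to take $\lambda=0$.

\begin{lemma}\label{Ltwist}
Let $\vp$ be a regular step symbol with three jumps. Let $f$ be a scalar step symbol with jumps at the same points and exponents $\lambda_j$. If the matrices $B_j+\lambda_jI$ satisfy (\ref{strip}), then $C(f\vp)=C(\vp)$.
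\end{lemma}
\begin{proof}
We have $(f\vp)^\eta=e^V\vp^\eta$, where $e^V=f^\eta$ and $V$ is a smooth scalar function. The symbols $e^{sV}\vp^\eta$ are regular, since $e^{sV}$ can be absorbed into the Wiener--Hopf factors. For $\alpha=VI$, formula (\ref{var}) involves only the determinants of these factors. So $E(e^V\vp^\eta)/E(\vp^\eta)$ depends only on $V$ and $\det\vp^\eta$.

The change in $b_j$ is $2\lambda_j\tr B_j+r\lambda_j^2$. By (\ref{smooth}), the ratio $F(f\vp)/F(\vp)$ thus depends only on $f$, $\det\vp$ and the $\tr B_j$. We may therefore replace $\vp$ by the scalar matrix $(\det\vp)^{1/r}I$ with exponents $\tr B_j/r$. With the jumps at $0,1,\infty$, both values of $F$ are then $1$.
\end{proof}

The second lemma is a relative form of the Kac--Akhiezer formula; compare \cite{BW}. Let $W_L(p)$ be the compression to $L^2(0,L)$ of the operator which multiplies $e^{iks}$ by $p(k)$. Write $\hat f(y)=\frac1{2\pi}\int f(k)e^{-iky}dk$.

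\begin{lemma}\label{LKA}
Let $\ell_0$ and $\ell_1$ be smooth functions on $\RR$ of sufficiently small supremum norm. Suppose that $\ell_0'$ and $\ell=\ell_1-\ell_0$ are Schwartz functions. Then, as $L\to\infty$,
\begin{multline*}
 \log\det\big(W_L(e^{\ell_1})W_L(e^{\ell_0})^{-1}\big)\\
 =L\hat\ell(0)+\int_0^\infty y\big(\hat\ell_1(y)\hat\ell_1(-y)-\hat\ell_0(y)\hat\ell_0(-y)\big)dy+o(1).
\end{multline*}
Here $\hat\ell_0$ and $\hat\ell_1$ are distributional transforms, which are smooth for $y\ne0$.
\end{lemma}
\begin{proof}
Put $\ell_t=\ell_0+t\ell$ and $p=e^{\ell_t}$. The left hand side is $\int_0^1\tr\big(W_L(\ell p)W_L(p)^{-1}\big)dt$. Let $\Pi_L,\Pi_-,\Pi_+$ denote multiplication by the indicators of $(0,L)$, $(-\infty,0)$, $(L,\infty)$, and identify symbols with their multipliers. Then
\[
 W_L(\ell p)=W_L(\ell)W_L(p)+\Pi_L\ell\,\Pi_-p\,\Pi_L+\Pi_L\ell\,\Pi_+p\,\Pi_L .
\]
The first term contributes $\tr W_L(\ell)=L\hat\ell(0)$. The Hankel operators of $\ell$ are of trace class, and $W_L(p)^{-1}$ converges strongly, with its adjoint, to the inverse on the half line. So the second term has a limit, and by the reflection $s\mapsto L-s$ so has the third. The convergence is bounded in $t$.

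After a Fourier transform, the sum of these two limits is (\ref{traces}), with the scalar symbol $p$ in place of $\vp$ and $\alpha=\ell$. If $\ell_t$ is a Schwartz function, Lemma \ref{LW} evaluates this sum as
\[
 \int_0^\infty y\big(\hat\ell_t(y)\hat\ell(-y)+\hat\ell_t(-y)\hat\ell(y)\big)dy .
\]
In general, multiply $\ell_t$ by a smooth cutoff function of $k/\Lambda$ and let $\Lambda\to\infty$. The traces converge, by strong convergence. The integrals converge by dominated convergence, since the functions $y\hat\ell_t(y)$ remain bounded and converge for $y\ne0$. Integration over $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tthree}]
We compute in two ways the constant for a symbol with four jumps. Let $B={\rm diag}(\beta_1,\dots,\beta_r)$, with distinct entries satisfying $|\Re\beta_a|<\frac12$. Let $e=(1,\dots,1)^T$, let $w\in\CC^r$ be small, and put $S=I+ew^T$. Define $\kappa$ and $A$ by
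\[
 \det S=1+\sum_aw_a=e^{2\pi i\kappa},\qquad S^{-1}e^{2\pi iB}=e^{2\pi iA},
\]
with $\kappa$ near $0$ and $A$ near $B$. The eigenvalues $\alpha_a$ of $A$ satisfy $\sum\alpha_a=\sum\beta_a-\kappa$.

Let $\vp_0$ equal $e^{2\pi iB}$ for $x<0$ and $I$ for $x>0$. Let $h$ equal $S$ on $J=(\ep,1)$ and $I$ elsewhere. Both symbols are regular. We consider $\vp^\ep=h\vp_0$, and put $L=-\log\ep$.

\smallskip
\emph{First evaluation.} The symbol $\vp^\ep$ is of the form treated in Theorem \ref{Tfact}. Here $\vin$ takes the values $e^{2\pi iB},I,S$ on $(-\infty,0),(0,1),(1,\infty)$, and $\vout(x)=\vin(1/x)$. The symbol $\vin$ is regular, being uniformly close to $\vp_0$. Its exponents have eigenvalues $\beta_a$ at $0$, $(0,\dots,0,-\kappa)$ at $1$, and $-\alpha_a$ at $\infty$. Since $C(\vout)=C(\vin)$, the theorem gives
\begin{equation}\label{first}
 F(\vp^\ep)\sim\ep^{\nu}\,C(\vin)^2,\qquad \nu=\sum_a(\alpha_a^2-\beta_a^2)-\kappa^2 .
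\end{equation}

\emph{Second evaluation.} We have $F(\vp_0)=1$ and $F(h)=(1-\ep)^{-2\kappa^2}$. The reflection $x\mapsto\ep/x$ preserves both $h$ and $\vp_0$. So the two determinants in (\ref{prod}) are equal, and
\begin{equation}\label{second}
 F(\vp^\ep)=(1-\ep)^{-2\kappa^2}\delta(h,\vp_0)^2 .
\end{equation}

We now reduce $\delta(h,\vp_0)$ to a scalar determinant. Put $R=\vp_0T(\vp_0)^{-1}P$, so that $PR=P$ and $RP=R$. Define $X=P1_Je$, acting from $L^2(J)$ to $H^2$. Define $Y=1_Jw^TR$ and $Y_0=1_Jw^TP$, acting in the other direction. Then
\[
 T(h\vp_0)T(\vp_0)^{-1}=I+XY,\qquad T(h)=I+XY_0 .
\]
The operator $Y-Y_0=1_Jw^TQ\vp_0T(\vp_0)^{-1}P$ is of trace class. Indeed, take a smooth $\rho$ with compact support in $(0,\infty)$, equal to $1$ near $\bar J$. Then $1_JQ\vp_0P=1_JQ\rho P+1_JQ(1-\rho)\vp_0P$, and both terms are of trace class as in Lemma \ref{Ltrace}. The identity $\det(I+UV)=\det(I+VU)$ now gives
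\[
 \delta(h,\vp_0)=\det\big((I+YX)(I+Y_0X)^{-1}\big).
\]

The symbol $\vp_0$ is diagonal, with entries $(x-i0)^{-\beta_a}(x+i0)^{\beta_a}$. Hence $R$ is diagonal, with entries $(x-i0)^{-\beta_a}P(x-i0)^{\beta_a}$. For $x,x'>0$ these have the kernels
\[
 \frac{(x'/x)^{\beta_a}}{2\pi i(x'-x-i0)} .
\]
Substitute $x=\ep e^s$, treating functions as half-densities. These kernels become convolutions, with multipliers $(1+e^{-2\pi(k-i\beta_a)})^{-1}$, as a residue calculation shows. Thus $I+YX=W_L(p_1)$, where
\begin{align*}
 p_1(k)&=1+\sum_a\frac{w_a}{1+e^{-2\pi(k-i\beta_a)}}
 =\frac{\det(S+e^{-2\pi k}e^{2\pi iB})}{\det(I+e^{-2\pi k}e^{2\pi iB})}\\
 &=e^{\pi i\kappa}\prod_a\frac{\cosh\pi(k-i\alpha_a)}{\cosh\pi(k-i\beta_a)} .
\end{align*}
In the same way $I+Y_0X=W_L(p_0)$, with $p_0(k)=e^{\pi i\kappa}\cosh\pi(k+i\kappa)/\cosh\pi k$.

Lemma \ref{LKA} applies to $\ell_i=\log p_i$. For $y\ne0$, the transform of $\log\cosh\pi(k-i\alpha)$ is $-e^{\alpha y}/(2y\sinh\frac y2)$. Therefore
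\[
 \hat\ell_1(y)=-\frac{\sum_a(e^{\alpha_ay}-e^{\beta_ay})}{2y\sinh\frac y2},\qquad
 \hat\ell_0(y)=-\frac{e^{-\kappa y}-1}{2y\sinh\frac y2},
\]
and letting $y\to0$ in the difference gives $\hat\ell(0)=-\nu/2$. We conclude that $\delta(h,\vp_0)\sim\ep^{\nu/2}e^{\mathcal I}$, where
\[
 \mathcal I=\int_0^\infty\frac{\sum_in_i(\cosh t_iy-1)}{4y\sinh^2\frac y2}\,dy .
\]
Here the $t_i$ run over $\alpha_a-\alpha_{a'}$ and $\beta_a-\beta_{a'}$ with weight $n_i=1$, over $\alpha_a-\beta_{a'}$ with weight $-2$, and over $\kappa$ with weight $2$. All ordered pairs $(a,a')$ are included.

These weights satisfy $\sum n_it_i^2=2\kappa^2-2(\sum\alpha_a-\sum\beta_a)^2=0$. With $\gamma_E$ denoting Euler's constant, we have
\begin{gather*}
 g(t)=e^{-(1+\gamma_E)t^2}\prod_{n\ge1}\Big(1-\frac{t^2}{n^2}\Big)^ne^{t^2/n},\\
 \log\Big(1-\frac{t^2}{n^2}\Big)=-2\int_0^\infty e^{-ny}(\cosh ty-1)\frac{dy}y .
\end{gather*}
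The exponential factors cancel in $\sum n_i\log g(t_i)$, and $\sum_nne^{-ny}=1/(4\sinh^2\frac y2)$. Hence $\mathcal I=-\frac12\sum_in_i\log g(t_i)$. Comparison of (\ref{first}) with (\ref{second}) gives $C(\vin)=\pm e^{\mathcal I}$. The sign is $+$, because both sides tend to $1$ as $w\to0$. As $g$ is even, this is (\ref{Cr}) with $\lambda=0$ and $\gamma_a=-\alpha_a$. By Lemma \ref{Ltwist}, applied with exponents $(0,\lambda,-\lambda)$, the formula also holds for small $\lambda$.

\small\normalsize
\smallskip
\emph{Continuation.} The parameters $(\beta,\gamma,\lambda,\kappa)$ allowed by (\ref{strip}) form a convex domain in a hyperplane. It stays connected when the points with two equal $\beta_a$ are removed. At each remaining point put $M_1=e^{2\pi iB}$ and $M_2=e^{2\pi i\lambda}(I+e\,\omega^T)$. With $m_a=e^{2\pi i\beta_a}$,
\[
 \det\big(\zeta-(I+e\,\omega^T)M_1\big)=\Big(1-\sum_a\frac{\omega_am_a}{\zeta-m_a}\Big)\prod_a(\zeta-m_a).
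\]
So there is a unique $\omega$, holomorphic in the parameters, for which $M_2M_1$ has eigenvalues $e^{-2\pi i\gamma_a}$. The values $M_1,I,M_2^{-1}$ then define a holomorphic family of step symbols with the prescribed exponents.

We have proved (\ref{Cr}) on an open subset of this family, namely for $\omega$ and $\lambda$ small. Both sides are holomorphic, the left by Proposition \ref{Ploc} and the right because its denominator has no zeros under (\ref{strip}). So (\ref{Cr}) holds on the whole family.

Finally, any symbol satisfying the hypothesis is a limit of such symbols for which $M_1$ has distinct eigenvalues, and the column vector of the rank one part of $M_2$ has no zero coordinate in the eigenbasis. Each of these is brought into our family by multiplication on the left and right by constant matrices. The general case follows by continuity.
\end{proof}

\begin{remark}
Take three equal arcs, and let $\vp$ equal
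\[
 \frac1{\sqrt2}\begin{pmatrix}1&e^{2\pi ij/3}\\-e^{-2\pi ij/3}&1\end{pmatrix}
\]
on the $j$-th arc. Then $\cos\pi\theta_j=\frac14$ and $C\approx0.936$. For $N=4,5,6$ the ratios of $D_N$ to the asymptotic value given by (\ref{three}) are approximately $0.985$, $0.985$ and $1.024$.
\end{remark}

\section{Monodromy Data and the Sixth Painlev\'e Equation}\label{SPVI}

We can now determine the constant $c$ in (\ref{main}). Let the step symbol $\vp$ have jumps at $0=x_1<\dots<x_{m-1}$ and $\infty$, where $m\ge4$. Let its values from left to right be $S_0,\dots,S_{m-1}$. Write $C(S,S',S'')$ for the constant (\ref{Cdef}) of the symbol with values $S,S',S''$. Let $s_k$ be the trace of the square of the exponent of $S_k^{-1}S_0$.

\begin{theorem}\label{Tgen}
Suppose that for $2\le k\le m-1$ the values $S_0,S_{k-1},S_k$ define a step symbol, and that $C(S_0,S_{k-1},S_k)\ne0$. Then $\tau\tau^\vee$ can be normalised so that
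\[
 \lim_{x_{m-2}\to0}\cdots\lim_{x_2\to0}\ \tau\tau^\vee\prod_{k=2}^{m-1}x_k^{\,s_{k-1}+b_k-s_k}=1 .
\]
With this normalisation, for all positions of the jumps,
\begin{equation}\label{gen}
 F(\vp)=\tau\tau^\vee\prod_{k=2}^{m-1}C(S_0,S_{k-1},S_k).
\end{equation}
If each of $B_2,\dots,B_{m-1}$ is a scalar plus a matrix of rank at most one, every factor in the product is given by (\ref{Cr}). This is always so for $r=2$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{Tfact} with $\ep=x_2$. The inner symbol has values $S_0,S_1,S_2$, and it is regular by Proposition \ref{Ploc}. The outer symbol is $\vp$ with the value $S_1$ removed. Repeat with $x_3,\dots,x_{m-2}$, and use (\ref{dil}) for the three-jump symbol which remains. This shows that the iterated limit of $F\prod_kx_k^{s_{k-1}+b_k-s_k}$ is the product in (\ref{gen}). As this is non-zero, $\vp$ is regular for some positions, and Theorem \ref{Ttau} applies.
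\end{proof}

For symbols with values in $SL_2(\CC)$ the hypothesis holds on a dense open set. For generic data the two $\tau$-functions are given by the explicit series of \cite{GL}.

We now specialise to \PVI, in the notation of \cite{Ji,FW06}. Let the jumps be at $\nu=0,t,1,\infty$ with $0<t<1$, and let the values lie in $SL_2(\CC)$. Let $B_\nu$ have eigenvalues $\pm\theta_\nu/2$, so that $|\Re\theta_\nu|<1$. The matrices
\[
 M_0=S_1^{-1}S_0,\quad M_t=S_2^{-1}S_1,\quad M_1=S_3^{-1}S_2,\quad M_\infty=S_0^{-1}S_3
\]
are the monodromy matrices of $\Psi_+$, and $M_\infty M_1M_tM_0=I$. Every such quadruple without negative eigenvalues arises in this way, whether it is reducible or not. Put
\[
 p_\nu=\tr M_\nu,\qquad p_{\nu\nu'}=\tr M_\nu M_{\nu'},\qquad p_{0t}=2\cos\pi\sigma .
\]
Jimbo's conditions are
\begin{equation}\label{Jcond}
 \theta_\nu\notin\ZZ,\qquad0<\Re\sigma<1,\qquad
 \theta_0\pm\theta_t\pm\sigma,\ \ \theta_\infty\pm\theta_1\pm\sigma\notin2\ZZ .
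\end{equation}
Under them he proved \cite{Ji} that the $\tau$-function can be normalised so that
\begin{equation}\label{Jbc}
 \tau(t)\sim t^{(\sigma^2-\theta_0^2-\theta_t^2)/4},\qquad t\to0 .
\end{equation}

\begin{theorem}\label{TPVI}
Assume (\ref{Jcond}). Then for $0<t<1$,
\begin{equation}\label{PVI}
 F(\vp)=C(\theta_0,\theta_t,\sigma)\,C(\sigma,\theta_1,\theta_\infty)\,\tau(t)\,\tau^\vee(t),
\end{equation}
with $C$ given by (\ref{C2}). Here $\tau$ and $\tau^\vee$ are $\tau$-functions of \PVI\ with parameters $\theta_\nu$, both normalised by (\ref{Jbc}). The first has monodromy invariants $(p_{0t},p_{t1},p_{01})$. The second has invariants $(p_{0t},p_{t1},p_{01}^\vee)$, where
\begin{equation}\label{vieta}
 p_{01}^\vee=p_0p_1+p_tp_\infty-p_{0t}p_{t1}-p_{01}.
\end{equation}
\end{theorem}
\begin{proof}
The symbol $\vp^{-1}$ has values $S_k^{-1}$. The invariants $p_\nu$, $p_{0t}$ and $p_{t1}$ are of the form $\tr S_j^{-1}S_k$. They are unchanged when the values are inverted, since $\tr X=\tr X^{-1}$ in $SL_2(\CC)$.

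For the remaining invariant we may take $S_1=I$. Then
\[
 p_{01}^\vee=\tr S_3S_2^{-1}S_0^{-1}=\tr M_0M_t^{-1}M_1M_t .
\]
The identity $\tr X\tr Y=\tr XY+\tr XY^{-1}$ gives
\begin{align*}
 p_{t1}p_{0t}&=\tr M_1M_t^2M_0+\tr M_1M_tM_0^{-1}M_t^{-1}\\
 &=(p_tp_\infty-p_{01})+(p_0p_1-p_{01}^\vee),
\end{align*}
where we have used $M_t^2=p_tM_t-I$ and $M_0^{-1}=p_0I-M_0$. This is (\ref{vieta}).

Both systems therefore satisfy (\ref{Jcond}), with the same $\sigma$. The zeros of $G$ are the non-positive integers, so the two constants in (\ref{PVI}) are non-zero. The formula now follows from Theorems \ref{Tgen} and \ref{Tthree}.
\end{proof}

\begin{remark}
The cubic equation of the monodromy manifold \cite{Ji,FW06} is quadratic in $p_{01}$, and (\ref{vieta}) is its second root. Thus the determinant pairs the two solutions of \PVI\ which share the same exponents at $t=0$ and at $t=1$.
\end{remark}

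\begin{remark}
For four jumps in any rank, Theorem \ref{Tfact} can be applied at both ends of $(0,1)$. Suppose that all four triples of values define regular step symbols. Let $b_{0t}$ and $b_{t1}$ be the traces of the squares of the exponents of $M_tM_0$ and $M_1M_t$. Then
\[
 \frac{\lim_{t\to1}(1-t)^{b_t+b_1-b_{t1}}\tau\tau^\vee}{\lim_{t\to0}t^{b_0+b_t-b_{0t}}\tau\tau^\vee}
 =\frac{C(S_1,S_2,S_3)\,C(S_0,S_1,S_3)}{C(S_0,S_1,S_2)\,C(S_0,S_2,S_3)} .
\]
This reduces the connection problem for $\tau\tau^\vee$ in every rank to three-jump constants. For $r=2$ the connection constant of a single $\tau$-function is known from \cite{ILP}.
\end{remark}

\begin{remark}
Some cases remain open. For $r\ge3$, three generic jumps give a monodromy representation which is not determined by its exponents, and we have no closed form for $C$. We have also not treated symbols with root type singularities, or jumps which violate (\ref{strip}). In the latter case a sum of competing terms is to be expected, as in the scalar theory \cite{DIK}.
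\end{remark}

\end{document}
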